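# GLOBAL CONVERGENCE TO LANE–EMDEN STARS FOR THE COMPRESSIBLE NAVIER–STOKES–POISSON SYSTEM WITH LARGE SPHERICALLY SYMMETRIC DATA

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study spherically symmetric motions of a viscous gaseous star in three dimensions, with constant viscosities and a stress-free boundary. There is no solid core and no outer pressure. For every adiabatic exponent $\gamma>4/3$ and data of arbitrary finite energy, we construct global weak solutions with a Lagrangian structure. We show that every such solution stays in a fixed ball and converges to the Lane–Emden star of the same mass. This removes the smallness assumption from the known convergence results. For data with a physical vacuum boundary, the radius converges at the rate $t^{-(\gamma-1)/\gamma}$. We compute the leading coefficient, which shows that this rate is optimal.

2020 Mathematics Subject Classification. 35Q35, 35R35, 35B40, 85A30.

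Key words and phrases. Navier–Stokes–Poisson system, Lane–Emden star, free boundary, large data, optimal decay.

## 1. INTRODUCTION

A viscous barotropic star occupying a region $\Omega(t)\subset\mathbb R^3$ is described by

$$\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\tag{1.1}$$

$$\partial_t(\rho\mathbf u)+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\operatorname{div}\mathfrak S+\rho\nabla\Psi=0,\tag{1.2}$$

for $t>0$ and $\mathbf z\in\Omega(t)$. The unknowns are the density $\rho$ and the velocity $\mathbf u$. The gravitational potential is $\Psi=-(4\pi|\mathbf z|)^{-1}*\rho$, and

$$\mathfrak S=\rho^\gamma I-\mu\Big(\nabla\mathbf u+\nabla\mathbf u^{\mathsf T}-\frac23(\operatorname{div}\mathbf u)I\Big)-\lambda(\operatorname{div}\mathbf u)I .$$

Throughout, $\gamma>4/3$, $\mu\ge0$ and $\lambda>0$ are constants. The boundary moves with the fluid and is free of stress:

$$\mathfrak S\mathbf n=0\quad\text{on }\partial\Omega(t).\tag{1.3}$$

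We consider spherically symmetric motions, so that $\Omega(t)$ is a ball $B_{R(t)}$. The initial data are only required to satisfy

$$\rho_0>0\ \text{ a.e. in }B_{R_0},\qquad \int_{B_{R_0}}\big(\rho_0^\gamma+\rho_0|\mathbf u_0|^2\big)\,\mathrm d\mathbf z<\infty .\tag{1.4}$$

We write the total mass as $4\pi M$.

For each $M>0$ there is one spherically symmetric equilibrium, the Lane–Emden star $\bar\rho$. It has a finite radius $\bar R$ and solves

$$\nabla\bar\rho^\gamma+\bar\rho\nabla\bar\Psi=0;\tag{1.5}$$

see Appendix A. The question addressed here is whether a viscous star that starts far from this equilibrium settles down to it.

We show that it does. For all data satisfying (1.4) there is a global solution in the sense of Definition 2.1, and every such solution satisfies

$$R(t)\to\bar R,\qquad \|\rho(t)-\bar\rho\|_{L^\gamma(\mathbb R^3)}\to0,\qquad \int\rho|\mathbf u|^2\,\mathrm d\mathbf z=o(t^{-1}).$$

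In particular, the star loses no mass, however large its initial kinetic energy is. If $\rho_0^{\gamma-1}$ vanishes at the boundary with a finite nonzero slope (a physical vacuum), then

$$R(t)=\bar R+\big(c_0+o(1)\big)\,t^{-(\gamma-1)/\gamma},$$

where $c_0$ is given explicitly in terms of the initial density.

Three obstacles have to be overcome.

- The Newtonian potential is bounded at infinity, so the energy does not prevent a part of the star from escaping. The same obstacle is familiar for aggregation–diffusion equations [3, 18].
- The inertial terms are singular at the centre. Smooth radial solutions of the Navier–Stokes equations without gravity can implode [16], so we work with weak solutions. Their density may be unbounded, and a vacuum cavity may open at the centre.
- The pressure vanishes at the surface, so the outer layers relax arbitrarily slowly.

We now review earlier work. Jang [7] proved local well-posedness of the radial problem, and Jang and Tice [8] proved that Lane–Emden stars are unstable for $6/5<\gamma<4/3$. The result closest to ours is due to Luo, Xin and Zeng [14]. They proved asymptotic stability for $4/3<\gamma<2$ under small radial perturbations in weighted Sobolev norms, with the rate $t^{-(\gamma-1)/\gamma+\varepsilon}$ for the radius. Density-dependent viscosities were treated in [15, 19]. Luo, Wang and Zeng [13] covered all $\gamma>4/3$ as well as white dwarfs. All these stability results are perturbative.

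For large data, global existence and stabilization have been studied for a gas surrounding a solid core [17, 5]. When the centre is included, global radial weak solutions of the Navier–Stokes equations were constructed by Hoff [6] and by Jiang and Zhang [9]. Kong and Li [11] constructed them for stars with $6/5<\gamma\le4/3$ and subcritical mass. To our knowledge, neither a uniform bound on the radius nor convergence to equilibrium was known for (1.1)–(1.3) with large data.

Our method starts from the work of Carrillo, Duan, Wróblewska-Kamińska and Zhang [2] on small perturbations for the one-dimensional Navier–Stokes–Riesz system. They write the steady pressure at a point as the total attraction across that point. The change in the attraction is then controlled by an average of the Lagrangian stretch, and it is weaker than the change in the pressure by the ratio of the critical exponent to $\gamma$. They use this both in an energy estimate [2, Lemma 3.1] and in a pointwise estimate [2, Lemma 3.4]. We develop nonlinear versions of both arguments for three-dimensional stars, where the ratio is $4/(3\gamma)$.

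Section 2 gives the Lagrangian formulation and the main results. Section 3 contains the a priori estimates. In Section 4 we construct solutions by a difference scheme and complete the proofs. The appendices collect facts on stationary states and some elementary inequalities.

## 2. LAGRANGIAN FORMULATION AND MAIN RESULTS

### 2.1. Lagrangian formulation

Write $z=|\mathbf z|$. For $0<x\le M$, define $r(t,x)$ by $\int_0^{r(t,x)}\rho z^2\,\mathrm dz=x$. Set

$$\eta:=\frac{r^3}3,\qquad v:=\partial_x\eta=\frac1\rho,\qquad u:=\partial_tr,\qquad p:=v^{-\gamma},\qquad V(t):=\eta(t,M)=\frac{R(t)^3}3,$$

and

$$\kappa:=\frac{4\mu}3,\qquad \nu:=\kappa+\lambda,\qquad \theta:=\frac\kappa\nu\in[0,1),\qquad \beta:=\frac{\gamma-1}\gamma\in\Big(\frac14,1\Big).$$

By (1.4), the initial values satisfy $\eta_{\rm in}(x)=\int_0^xv_{\rm in}$, with $v_{\rm in},v_{\rm in}^{1-\gamma}\in L^1(0,M)$ and $u_{\rm in}\in L^2(0,M)$.

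Let $d:=\operatorname{div}\mathbf u$, which equals $\partial_tv/v$ along particle paths. For radial fields the viscous force is $\nu\nabla d$, and the normal stress at the boundary is $p-\nu d+4\mu\dot R/R$. Hence (1.2) and (1.3) become

$$\partial_tu+r^2\partial_x\sigma+\frac x{r^2}=0,\qquad \sigma:=p-\nu\frac{\partial_tv}v+\kappa\frac{\dot V}V,\qquad \sigma(t,M)=0 .$$

Dividing by $r^2$ and integrating over $(x,M)$ gives

$$p-\nu\frac{\partial_tv}v+\kappa\frac{\dot V}V=\partial_t\psi+P+Q,\tag{2.1}$$

where

$$\psi:=\int_x^M\frac u{r^2}\,\mathrm dy,\qquad P:=\int_x^M\frac y{r^4}\,\mathrm dy,\qquad Q:=2\int_x^M\frac{u^2}{r^3}\,\mathrm dy .$$

The energy is $E:=K+U-G$, where

$$K:=\frac12\int_0^Mu^2\,\mathrm dx,\qquad U:=\frac1{\gamma-1}\int_0^Mv^{1-\gamma}\,\mathrm dx,\qquad G:=\int_0^M\frac xr\,\mathrm dx .$$

We also set $D(t):=\int_0^{R(t)}d^2z^2\,\mathrm dz$. The viscous dissipation is

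$$\nu D-\kappa\frac{\dot V^2}V=\lambda D+\kappa\int_0^R\Big(d-\frac{\dot V}V\Big)^2z^2\,\mathrm dz\ \ge\ \lambda D.\tag{2.2}$$

Bars denote quantities belonging to the Lane–Emden star. Equation (1.5) says that its pressure equals the weight of the overlying gas:

$$\bar p(x)=\int_x^Mw(y)\,\mathrm dy,\qquad w(x):=\frac x{\bar r(x)^4}.\tag{2.3}$$

### 2.2. Main results

**Definition 2.1.** A pair $(\eta,d)$ is a *finite energy solution* if the following conditions hold.

(1) The function $\eta$ is continuous on $[0,\infty)\times[0,M]$, $\eta(0,\cdot)=\eta_{\rm in}$, and
$$\eta(t,x)=W(t)+\int_0^xv(t,y)\,\mathrm dy,\qquad W(t)\ge0 .$$
For a.e. $x$, the function $v(\cdot,x)$ is positive and locally absolutely continuous on $[0,\infty)$. The velocity $u=\partial_tr$ is weakly continuous from $[0,\infty)$ to $L^2(0,M)$, and $u(0)=u_{\rm in}$.

(2) $D\in L^1_{\rm loc}[0,\infty)$, and $\partial_t\eta(t,x)=\int_0^{r(t,x)}d(t,z)z^2\,\mathrm dz$ for every $x\in[0,M]$. In particular, $\partial_tv=v\,d(t,r)$.

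(3) $U(t)$ is finite for all $t$. For $t_1=0$ and a.e. $t_1>0$, and for all $t_2\ge t_1$,
$$E(t_2)+\int_{t_1}^{t_2}\Big(\nu D-\kappa\frac{\dot V^2}V\Big)\mathrm dt\le E(t_1).\tag{2.4}$$

(4) For a.e. $x$, the function $\psi(\cdot,x)$ is locally absolutely continuous on $[0,\infty)$, and (2.1) holds for a.e. $t$.

(5) For every odd $\varphi\in C^\infty(\mathbb R)$, with $f(z):=\varphi'(z)+2\varphi(z)/z$, and all $t_2\ge t_1\ge0$,
$$\begin{aligned}\Big[\int_0^Mu\varphi(r)\,\mathrm dx\Big]_{t_1}^{t_2}={}&\int_{t_1}^{t_2}\!\!\int_0^M\Big(u^2\varphi'(r)+v^{1-\gamma}f(r)-\frac x{r^2}\varphi(r)\Big)\mathrm dx\,\mathrm dt\\&-\int_{t_1}^{t_2}\!\!\int_0^R\Big(\nu d-\kappa\frac{\dot V}V\Big)fz^2\,\mathrm dz\,\mathrm dt .\end{aligned}\tag{2.5}$$

**Remark 2.1.** The quantity $4\pi W(t)$ is the volume of a possible central cavity. Define $\rho(t,r(t,x)):=1/v(t,x)$, and set $\rho=0$ in the cavity and outside the star. Let $\mathbf u$ be the radial field with divergence $d$. Then $u=\partial_tr$ gives (1.1), and (2.5) is the usual weak form of (1.2)–(1.3), tested with $\varphi(z)\mathbf z/z$. Thus $(\rho,\mathbf u)$ is a weak solution in the whole ball $B_{R(t)}$, including its centre. Conversely, a global classical solution with positive density inside the star satisfies Definition 2.1 with $W=0$.

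Our first result concerns arbitrary data.

**Theorem 2.1.** *Let $\gamma>4/3$, $\mu\ge0$ and $\lambda>0$, and let the spherically symmetric data satisfy (1.4). Then a finite energy solution exists. Every finite energy solution satisfies*

$$\sup_{t\ge0}R(t)\le C(\gamma,\mu,\lambda,M,R_0,E(0)).\tag{2.6}$$

*Moreover, as $t\to\infty$,*

$$\sup_{0\le x\le M}|r(t,x)-\bar r(x)|+\|\rho(t)-\bar\rho\|_{L^\gamma(\mathbb R^3)}\to0,\qquad K(t)\le E(t)-\bar E=o(t^{-1}).\tag{2.7}$$

The rate of convergence is decided by the initial density near the surface. Put

$$h_0(z):=\rho_0(z)^{-\gamma}\int_z^{R_0}\rho_0(y)y^2\,\mathrm dy .$$

**Theorem 2.2.** *In the setting of Theorem 2.1, suppose that $h_0$ is bounded near $R_0$. Then for every finite energy solution there is a constant $C$ such that*

$$|R(t)-\bar R|+W(t)+\|v(t)-\bar v\|_{L^1}\le C(1+t)^{-\beta},\qquad E(t)-\bar E\le C(1+t)^{-1-\beta}.\tag{2.8}$$

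*If $h_0(z)\to\ell\in[0,\infty)$ as $z\to R_0$, then*

$$\lim_{t\to\infty}t^\beta\big(R(t)-\bar R\big)=\frac{\bar R^2}M\Big(\frac\nu\gamma\Big)^{\beta}\int_0^\infty\Big[\big(1+(\Lambda-1)e^{-y}\big)^{1/\gamma}-1\Big]y^{-1/\gamma}\,\mathrm dy,\tag{2.9}$$

*where*

$$\Lambda:=\frac{\ell M}{\bar R^4}\Big(\frac{\bar R}{R_0}\Big)^{4\gamma\mu/\nu}.$$

**Remark 2.2.** For a physical vacuum, $\rho_0^{\gamma-1}\sim c_1(R_0-z)$ with $c_1>0$, one has $\ell=\beta R_0^2/c_1$. If $\rho_0$ is bounded below near $R_0$, then $\ell=0$.

**Remark 2.3.** The limit (2.9) has the sign of $\Lambda-1$. For the dilated star $\rho_0=q^{-3}\bar\rho(\cdot/q)$ one finds $\Lambda=q^{3\gamma\lambda/\nu}$. So the rate $t^{-\beta}$ cannot be improved, even for small perturbations.

**Remark 2.4.** We do not prove uniqueness of finite energy solutions. The conclusions hold for each of them.

We describe the main ideas of the proof. Equation (2.1) can be solved for $v^\gamma$, a device that goes back to Kazhikhov and Shelukhin [10] and is used in [14, 2]. If the volume stays below $V_*$, the weight $P$ is at least $cV_*^{-4/3}\bar p$. The pressure can then sustain a stretch of order $V_*^{4/(3\gamma)}$ only, which is much smaller than $V_*$.

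This pointwise argument fails near the centre, where $\psi$ is unbounded. There we use an integrated version, with a multiplier that measures the cavity and the overstretched gas. Over a time interval of length $T$, gravity contributes $-cV_*^{-1/3}T$, while all inertial errors add up to $O(\sqrt{1+T})$. This bounds the radius.

The exponent $4/(3\gamma)$ then identifies the limit. Identity (2.3) and Jensen's inequality give the coercivity needed for decay. Finally, the layer $M-x\lesssim1/t$ produces (2.9).

*Notations.* The letters $c$ and $C$ denote positive constants depending only on $\gamma,\mu,\lambda,M,R_0$ and $E(0)$. Further dependence is shown by subscripts. In Lemma 3.8 and Section 4.2 the constants may also depend on the solution, but never on $t$. Integrals without limits are taken in $x$ over $(0,M)$. The local and mean stretches are

$$s:=v/\bar v,\qquad \zeta:=\eta/\bar\eta .$$

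## 3. A PRIORI ESTIMATES

In this section $(\eta,d)$ is an arbitrary finite energy solution.

### 3.1. Basic estimates

**Lemma 3.1.** *For all $t\ge0$,*

$$K+U+G\le C,\qquad \int_0^\infty D\,\mathrm dt\le C,\qquad \eta(t,x)\ge cx^{1/\beta}.\tag{3.1}$$

*For a.e. $(t,x)$,*

$$|\partial_t\eta|\le\sqrt{\eta D},\qquad \int_0^x|\partial_tv|\,\mathrm dy\le\sqrt{\eta D},\qquad |\dot V|\le\sqrt{VD},\qquad u^2\le\frac Dr.\tag{3.2}$$

*Proof.* Hölder's inequality gives $x\le((\gamma-1)U)^{1/\gamma}\eta^\beta$. Hence

$$r^{-1}\le CU^{1/(3\gamma-3)}x^{-1/(3\beta)}.$$

Since $1/(3\beta)<4/3$, we get $G\le CU^{1/(3\gamma-3)}$. The last exponent is less than one, so (2.4) and (2.2) yield (3.1). The bounds (3.2) follow from condition (2), the Cauchy–Schwarz inequality and $\partial_t\eta=r^2u$. □

For $\gamma\le3/2$ the energy does not control the central potential

$$g(t):=\int\frac{\mathrm dx}{r}.$$

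We bound it in time average, using a test function that is singular at the origin. Concentration at the centre was excluded in a related way in [9].

**Lemma 3.2.** *For all $t\ge0$,*

$$\int_t^{t+1}\!\!\int(u^2+v^{1-\gamma})r^{-1/2}\,\mathrm dx\,\mathrm d\tau+\int_t^{t+1}g\,\mathrm d\tau\le C.\tag{3.3}$$

*The function $\mathcal I:=\sqrt{DKg}$ satisfies $K\le\mathcal I$ a.e., and*

$$\int_{t_1}^{t_2}\mathcal I\,\mathrm dt\le C(1+t_2-t_1)^{1/2}\Big(\sup_{[t_1,t_2]}K\Big)^{1/2}\Big(\int_{t_1}^{t_2}D\,\mathrm dt\Big)^{1/2}.\tag{3.4}$$

*Proof.* Let $0\le\chi\le1$ be an even cutoff, equal to one on $[-1,1]$ and supported in $(-2,2)$. In (2.5) take

$$\varphi(z)=z(z^2+\varepsilon^2)^{-1/4}\chi(z),\qquad 0<\varepsilon<1 .$$

On $(0,1]$ we have $f\ge\varphi'\ge\frac12(z^2+\varepsilon^2)^{-1/4}$. On $[1,\infty)$ both $f$ and $\varphi'$ are bounded uniformly in $\varepsilon$. Moreover, $|\varphi|\le\min\{z^{1/2},2\}$ and $|f|\le Cz^{-1/2}\mathbf 1_{z<2}$.

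The left side of (2.5) is therefore bounded. The viscous term is at most $C\sqrt D$, because $V\ge c$. The gravitational term is at most

$$\int xr^{-3/2}\,\mathrm dx\le C\int x^{1-1/(2\beta)}\,\mathrm dx\le C,$$

because $\beta>1/4$. Letting $\varepsilon\to0$ bounds the first integral in (3.3).

Put $q=1+\frac1{2(\gamma-1)}<3$. Young's inequality gives

$$r^{-1}=(v^{1-\gamma}r^{-1/2})^{1/\gamma}(vr^{-q})^\beta\le v^{1-\gamma}r^{-1/2}+vr^{-q}.$$

Since $\int_{\{r\le1\}}vr^{-q}\,\mathrm dx\le\int_0^1z^{2-q}\,\mathrm dz$, the bound on $g$ follows.

Finally, $K\le Dg$ by (3.2), so $K\le\mathcal I$. The Cauchy–Schwarz inequality gives (3.4). □

### 3.2. Pointwise estimates

By (A.1),

$$P\ge\frac{M^2-x^2}{2R^4}\ge cV^{-4/3}\bar p\qquad\text{on }(0,M).\tag{3.5}$$

For $x\ge\delta>0$, Lemma 3.1 gives

$$|\psi|\le C_\delta\min\{\sqrt K,\sqrt D\},\qquad P\le C_\delta\bar p,\qquad 0\le Q\le C_\delta\bar pD.\tag{3.6}$$

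Define

$$k:=\gamma/\nu,\qquad A:=e^{k\psi}(\bar V/V)^{\gamma\theta},\qquad Z:=Av^\gamma .$$

**Lemma 3.3.** *For a.e. $x$ we have $\partial_tZ=k\big(A-(P+Q)Z\big)$, and hence*

$$Z(t)=Z(0)e^{-k\int_0^t(P+Q)}+k\int_0^tA(\tau)e^{-k\int_\tau^t(P+Q)}\,\mathrm d\tau.\tag{3.7}$$

*Let $\theta_1:=\max\{\theta,4/(3\gamma)\}<1$. If $V\le V_*$ on $[0,t]$, then*

$$v(t,x)\le C_\delta V_*^{\theta_1}\big(v_{\rm in}(x)+\bar v(x)\big)\qquad\text{for a.e. }x\ge\delta.\tag{3.8}$$

*Proof.* Equation (2.1) reads $\partial_t\log Z=k(p-P-Q)$, and $pZ=A$. This proves (3.7).

Since $Q\ge0$, we have $Z(t)\le\max\{Z(0),\sup_{[0,t]}A/P\}$. By (3.5) and (3.6),

$$A/P\le C_\delta V^{4/3-\gamma\theta}\,\bar v^\gamma\qquad\text{for }x\ge\delta .$$

Using $c\le V\le V_*$, we conclude that

$$v^\gamma=Z/A\le C_\delta V_*^{\gamma\theta}\Big(v_{\rm in}^\gamma+V_*^{(4/3-\gamma\theta)_+}\bar v^\gamma\Big),$$

which implies (3.8). □

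### 3.3. Uniform bound on the radius

Taking $\varphi(z)=z/3$ in (2.5) gives the virial identity

$$\frac{\mathrm d}{\mathrm dt}\Big(\frac13\int ur\,\mathrm dx+\lambda V\Big)=\frac23K+(\gamma-1)U-\frac13G.\tag{3.9}$$

We combine it with weighted integrals of (2.1).

**Lemma 3.4.** *Let $\omega\ge0$ be measurable on $[t_1,t_2]\times(0,M)$ and absolutely continuous in $t$ for a.e. $x$. Assume that $p\omega$ is integrable and that*

$$\omega\le2v+\bar v\mathbf 1_{x\ge M/2},\qquad |\partial_t\omega|\le2|\partial_tv|+v|\dot V|/V .$$

*Set*

$$\xi:=\eta-\int_0^x\omega\,\mathrm dy,\qquad X:=\int\frac{u\xi}{r^2}\,\mathrm dx,\qquad \mathcal D:=\int\frac{x\xi}{r^4}\,\mathrm dx-\int p(v-\omega)\,\mathrm dx .$$

*Then*

$$[X+\nu V]_{t_1}^{t_2}-\nu\int\Big(\int_{t_1}^{t_2}\omega\frac{\partial_tv}v\,\mathrm dt\Big)\mathrm dx-\kappa\int_{t_1}^{t_2}\xi(t,M)\frac{\dot V}V\,\mathrm dt=\int_{t_1}^{t_2}(\mathcal R-\mathcal D)\,\mathrm dt,\tag{3.10}$$

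*where $|X|\le CR\sqrt K$ and $|\mathcal R|\le C\mathcal I$.*

*Proof.* For a function $F(t,x)$ write

$$\mathcal R[F]:=\int\Big(\frac{u\,\partial_tF}{r^2}-\frac{2u^2F}{r^3}\Big)\mathrm dx .$$

Since $\mathcal R[\eta]=\frac23K$, identity (3.9) is (3.10) with $\omega=0$ and $\mathcal R=\mathcal R[\eta]$.

Now let $F=\int_0^x\omega\,\mathrm dy$. By Lemma 3.1,

$$F\le C\eta,\qquad \int_0^x|\partial_t\omega|\,\mathrm dy\le C\sqrt{\eta D}.$$

Fubini's theorem then gives

$$\int\omega|\psi|\le CR\sqrt K,\qquad \int\omega(P+Q)\le C(G+K),\qquad \int|\partial_t\omega||\psi|\le C\sqrt D\int|u|r^{-1/2}\le C\mathcal I .$$

Multiply (2.1) by $\omega$, and integrate first in $t$ and then in $x$. The preceding bounds justify this, and we obtain

$$\begin{aligned}&\Big[\int\frac{uF}{r^2}\,\mathrm dx\Big]_{t_1}^{t_2}+\nu\int\!\!\int_{t_1}^{t_2}\omega\frac{\partial_tv}v\,\mathrm dt\,\mathrm dx-\kappa\int_{t_1}^{t_2}F(t,M)\frac{\dot V}V\,\mathrm dt\\&\qquad=\int_{t_1}^{t_2}\Big(\int p\omega\,\mathrm dx-\int\frac{xF}{r^4}\,\mathrm dx+\mathcal R[F]\Big)\mathrm dt .\end{aligned}$$

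Subtracting this from the virial identity gives (3.10) with $\mathcal R=\mathcal R[\xi]$. The bounds on $X$ and $\mathcal R$ follow from $|\xi|\le C\eta$, $|\partial_t\xi|\le C\sqrt{\eta D}$ and $K\le\mathcal I$. □

The next lemma is the main estimate for large data.

**Lemma 3.5.** *We have $V(t)\le C$ for all $t\ge0$. Moreover, there are times $t_n\to\infty$ such that*

$$\limsup_{n\to\infty}\eta(t_n,x)\le C\bar\eta(x),\qquad 0<x\le M.\tag{3.11}$$

*Proof.* **Step 1. An inequality for the excess volume.** Suppose that $c_*V_*\le V\le V_*$ on $[t_1,t_2]$, where $0<c_*\le1$ and $V_*\ge1$. Constants in this step may depend on $c_*$, but not on $V_*$. Put

$$a(t):=(V/V_*)^\theta\in[c_*,1],\qquad L:=C_1V_*^{4/(3\gamma)},\qquad \omega:=\min\{v,La\bar v\}.$$

Lemma 3.4 applies. The function $\xi=W+\int_0^x(v-La\bar v)_+\,\mathrm dy$ is nonnegative and nondecreasing in $x$.

Where $v>\omega$, we have $p\le(La)^{-\gamma}\bar p$. By (3.5) we may fix $C_1$ so large that $p\le P/2$ there. Since $\int P(v-\omega)\le\int x\xi r^{-4}$, it follows that

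$$\mathcal D\ge\frac12\int\frac{x\xi}{r^4}\,\mathrm dx\ge cV_*^{-4/3}\xi(t,M/2).\tag{3.12}$$

Let $B(y)=y-1-\log y$ for $y\ge1$ and $B(y)=0$ for $y\le1$. Define

$$Y:=\frac Wa+\int L\bar v\,B\Big(\frac v{La\bar v}\Big)\mathrm dx .$$

From $0\le y-B(y)\le2\sqrt y$ and the Cauchy–Schwarz inequality,

$$0\le Y\le\frac Va\le Y+C\sqrt{LV_*}.\tag{3.13}$$

Because $\nu\dot a/a=\kappa\dot V/V$, we have

$$\begin{aligned}\nu a\dot Y&=\nu\Big(\dot W-W\frac{\dot a}a\Big)+\nu\int(v-\omega)\Big(\frac{\partial_tv}v-\frac{\dot a}a\Big)\mathrm dx\\&=\nu\dot V-\nu\int\omega\frac{\partial_tv}v\,\mathrm dx-\kappa\xi(t,M)\frac{\dot V}V .\end{aligned}$$

Thus (3.10), applied on subintervals, gives $\nu a\dot Y+\dot X=\mathcal R-\mathcal D$. Equivalently,

$$\frac{\mathrm d}{\mathrm dt}\Big(\nu Y+\frac Xa\Big)=\frac1a\Big(\mathcal R-X\frac{\dot a}a-\mathcal D\Big).$$

Here $|X|\le CV_*^{1/3}$. Also $|X\dot a/a|\le C\sqrt{KD/R}\le C\mathcal I$, since $g\ge M/R$. By (3.12) and (3.4),

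$$\nu[Y]_{t_1}^{t_2}+cV_*^{-4/3}\int_{t_1}^{t_2}\xi(t,M/2)\,\mathrm dt\le CV_*^{1/3}+C(1+t_2-t_1)^{1/2}.\tag{3.14}$$

**Step 2. The bound on $V$.** Suppose that $V$ reaches a large value $V_*>2V(0)$. Let $t_2$ be the first time at which $V=V_*$. Let $t_1$ be the last earlier time at which $V=V_*/2$, and put $T=t_2-t_1$. We apply Step 1 with $c_*=1/2$.

Since $L=o(V_*)$ and $\theta<1$, (3.13) gives

$$[Y]_{t_1}^{t_2}\ge(1-2^{\theta-1})V_*-C\sqrt{LV_*}\ge cV_* .$$

By (3.8), on $[t_1,t_2]$ we have

$$\xi(t,M/2)\ge V-\int_{M/2}^Mv\,\mathrm dx-L\bar V\ge\frac{V_*}2-CV_*^{\theta_1}\ge\frac{V_*}4 .$$

Therefore (3.14) and Young's inequality yield

$$cV_*\le CV_*^{1/3}+C\sqrt{1+T}-cV_*^{-1/3}T\le CV_*^{1/3}.$$

Hence $V_*\le C$.

**Step 3. Proof of (3.11).** Now $c\le V\le C$ for all times, so Step 1 applies on $[0,T]$ with $V_*$, $c_*$ and $L$ independent of $T$. By (3.13) and (3.14),

$$\int_0^T\xi(t,M/2)\,\mathrm dt\le C\sqrt{1+T}.$$

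So $\xi(t_n,M/2)\to0$ along some sequence $t_n\to\infty$. For $x\le M/2$ we have $\eta(t_n,x)\le\xi(t_n,M/2)+L\bar\eta(x)$. For $x\ge M/2$, (3.11) follows from $V\le C$. □

With $V$ bounded, (3.5)–(3.8) give

$$P\ge c\bar p,\qquad v\le C_\delta(v_{\rm in}+\bar v)\quad\text{for }x\ge\delta,\tag{3.15}$$

and

$$s^\gamma=\frac{\bar pZ}A\ge c\bar p\int_0^te^{-C\bar p(t-\tau)}\,\mathrm d\tau\ge c\min\{1,t(M-x)\}\quad\text{for }x\ge\frac M2.\tag{3.16}$$

### 3.4. Convergence and decay of the energy

Let $\phi_q(y):=\int_1^y(1-\tau^{-q})\,\mathrm d\tau$, and define

$$\Phi(t,x):=W+\int_0^x\bar v\,\phi_\gamma(s)\,\mathrm dy,\qquad \mathcal J(t):=\int w\Phi\,\mathrm dx=\bar p(0)W+\int\bar p\bar v\,\phi_\gamma(s)\,\mathrm dx .$$

The last equality is (A.2). Since $\Phi$ is nondecreasing in $x$,

$$\Phi(t,M/2)+\mathcal J(t)\le C\int_{M/2}^Mw\Phi\,\mathrm dx.\tag{3.17}$$

The following lemma is a nonlinear counterpart of [2, (3.14)]. Jensen's inequality was used in a similar way for aggregation–diffusion energies in [1].

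**Lemma 3.6.** *For all $t\ge0$,*

$$K+c\mathcal J\le E-\bar E\le K+\mathcal J.\tag{3.18}$$

*Proof.* Since $x/r=3w\bar\eta\,\zeta^{-1/3}$, we have

$$U-\bar U=\int\bar p\bar v\,\phi_\gamma(s)-\int\bar p(v-\bar v),\qquad G-\bar G=\int w\bar\eta\,\phi_{4/3}(\zeta)-\int w(\eta-\bar\eta).$$

By (A.2), $\int w(\eta-\bar\eta)=\bar p(0)W+\int\bar p(v-\bar v)$. Hence

$$E-\bar E=K+\int w\big(\Phi-\bar\eta\,\phi_{4/3}(\zeta)\big)\,\mathrm dx .$$

This gives the upper bound.

Lemma B.1 shows that

$$\bar\eta\,\phi_\gamma(\zeta)\le\Phi.\tag{3.19}$$

By Lemma B.2(a), the last integrand is therefore nonnegative. For $x\ge M/2$ we have $\zeta\le C$, so there the integrand is at least $cw\Phi$. Now use (3.17). □

Set

$$\mathcal E(t):=\sup_{\tau\ge t}\big(E(\tau)-\bar E\big),\qquad N(t):=W(t)+\|v(t)-\bar v\|_{L^1},\qquad e(t):=\sqrt{\mathcal E(t)}+\sup_{\tau\ge t}N(\tau).$$

The functions $\mathcal E$ and $e$ are bounded and nonincreasing, and $|\eta-\bar\eta|\le N$. By (2.4) and (3.18),

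$$\mathcal E=E-\bar E\ \text{ a.e.},\qquad \lambda\int_t^\infty D\,\mathrm d\tau\le\mathcal E(t).\tag{3.20}$$

Lemma B.2(b), the Cauchy–Schwarz inequality and (3.18) give

$$W+\int_0^{M-\delta}|v-\bar v|\,\mathrm dx\le C_\delta\big(\mathcal J+\sqrt{\mathcal J}\big)\le C_\delta\sqrt{\mathcal E}.\tag{3.21}$$

**Lemma 3.7.** *We have $e(t)\to0$ as $t\to\infty$.*

*Proof.* **Step 1. A limit configuration.** Take $t_n$ from Lemma 3.5. By Helly's theorem, after passing to a subsequence, $\eta(t_n,x)\to\eta_\infty(x)$ for every $x$. For $x>0$,

$$cx^{1/\beta}\le\eta_\infty(x)\le C\bar\eta(x).$$

Since $|\partial_t\eta|\le C\sqrt D$ and $D$ is integrable, $\eta(t_n+\tau,x)\to\eta_\infty(x)$ locally uniformly in $\tau\in\mathbb R$.

Fix $x\in(0,M)$ for which (3.7) holds. As functions of $\tau$, and in $L^1_{\rm loc}(\mathbb R)$,

$$P(t_n+\tau,x)\to P_\infty(x):=\int_x^M\frac{y\,\mathrm dy}{(3\eta_\infty)^{4/3}} .$$

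By (3.6), $Q$ and $\psi$ tend to zero in the same sense. So $A$ tends to a positive constant $A_\infty$, and it stays bounded above and below.

Since $P\ge c\bar p(x)>0$, formula (3.7) gives $Z(t_n+\tau,x)\to A_\infty/P_\infty(x)$. Consequently

$$\int_0^1v(t_n+\tau,x)\,\mathrm d\tau\to P_\infty(x)^{-1/\gamma}.$$

By (3.15) we may integrate this limit over $(\delta,x)$. Letting $\delta\to0$ and using $\eta_\infty\le C\bar\eta$, we obtain

$$\eta_\infty(x)=\int_0^xP_\infty^{-1/\gamma}\,\mathrm dy.\tag{3.22}$$

**Step 2. The limit is not stretched.** Let $q:=\sup_{x>0}\eta_\infty/\bar\eta\in(0,\infty)$. By (2.3), $P_\infty\ge q^{-4/3}\bar p$. Then (3.22) gives $q\le q^{4/(3\gamma)}$, so $q\le1$. By Fatou's lemma,

$$\liminf_{n\to\infty}G(t_n+\tau)\ge\bar G\qquad\text{for every }\tau .$$

**Step 3. The limit of the energy.** Average (3.9) over $[t_n,t_n+T]$. The left side is $O(1/T)$. The average of $K$ tends to zero as $n\to\infty$, by (3.4). Eliminating $U$ and using (A.3), we get

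$$\bar E+\lim_{t\to\infty}\mathcal E(t)\le-\Big(1-\frac1{3(\gamma-1)}\Big)\bar G+\frac CT=\bar E+\frac CT .$$

Hence $\mathcal E(t)\to0$. Then $N(t)\to0$ by (3.21) and (3.15). □

To obtain a rate we use the multiplier $\eta-\bar\eta$, as in [14] and [2, Lemma 3.2]. It has to be truncated near the centre.

**Lemma 3.8.** *For all sufficiently large $t$,*

$$\mathcal E(t)\le\frac Ct\big(e(t/2)+t^{-\beta}\big).\tag{3.23}$$

*Proof.* For $t\ge1$ let $S(t):=\{x<M/2:\ s<1/2\}$. Take $\omega=2v$ on $S$ and $\omega=\bar v$ elsewhere. Thus $\omega=\min\{\bar v,2v\}$ for $x<M/2$. By (3.16), $p$ is bounded for $x\ge M/2$, so Lemma 3.4 applies.

Write $v-\omega=\bar vb$, where $b=-s$ on $S$ and $b=s-1$ elsewhere. Then

$$\xi=W+\int_0^x\bar vb\,\mathrm dy=\eta-\bar\eta+m,\qquad m(t,x):=\int_{S\cap(0,x)}\bar v(1-2s)\,\mathrm dy .$$

We have $0\le m\le C\Phi$. By (3.17), $m(t,M)=m(t,M/2)\le C\mathcal J$.

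**Step 1. Coercivity.** We claim that

$$\mathcal D\ge c\mathcal J\qquad\text{for large }t.\tag{3.24}$$

By (A.2),

$$\mathcal D=\int w\Big(\Gamma-(1-\zeta^{-4/3})\xi\Big)\mathrm dx,\qquad \Gamma:=W+\int_0^x\bar v(1-s^{-\gamma})b\,\mathrm dy .$$

In the notation of Lemma B.2(c), $(1-s^{-\gamma})b\ge\phi_*(s)$. In particular, $\Gamma\ge c\Phi$.

Fix $4/3<\gamma_1<\gamma_2<\gamma$, and let $\varepsilon$ be small. Where $|\zeta-1|\le\varepsilon$, Lemmas B.1 and B.2(c) give $\gamma_2\bar\eta(\zeta-1)^2\le\Gamma$. At such points,

$$(1-\zeta^{-4/3})\xi\le\gamma_1\bar\eta(\zeta-1)^2+C\varepsilon m\le\Big(\frac{\gamma_1}{\gamma_2}+C\varepsilon\Big)\Gamma .$$

We fix $\varepsilon$ so that the last factor is less than one.

Let $\delta<M/2$. By Lemma 3.7, for large $t$ the set where $|\zeta-1|>\varepsilon$ lies in $(0,\delta)$. There $|\xi|\le\eta$, since $|b|\le s$. Lemma B.2(b) and (3.19) then give

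$$|(1-\zeta^{-4/3})\xi|\le\bar\eta\,(\zeta+\zeta^{-1/3})\le C_\varepsilon\Phi .$$

Combining the two cases,

$$\mathcal D\ge c\mathcal J-C_\varepsilon\Phi(t,M/2)\int_0^\delta w\,\mathrm dx .$$

Since $w$ is integrable, (3.17) yields (3.24) when $\delta$ is small.

**Step 2. The viscous terms.** Let $\mathcal L:=2s-1-\log2$ on $S$, and $\mathcal L:=\log s$ elsewhere. Then $\omega\,\partial_tv/v=\bar v\,\partial_t\mathcal L$. Identity (3.10) becomes

$$[\mathcal H]_{t_1}^{t_2}+\int_{t_1}^{t_2}\mathcal D\,\mathrm dt=\int_{t_1}^{t_2}\Big(\mathcal R+\kappa m(t,M)\frac{\dot V}V\Big)\mathrm dt,\tag{3.25}$$

where

$$\mathcal H:=X+\lambda(V-\bar V)+\kappa\bar V\log(V/\bar V)-\nu\int\bar v\mathcal L\,\mathrm dx .$$

If $x<M/2$ or $t(M-x)\ge1$, then $|\mathcal L|\le C|s-1|$; in the second case we use (3.16). On the remaining set, (3.16) gives

$$|\mathcal L|\le|s-1|+C+|\log(t(M-x))| .$$

Since $\bar v\le C(M-x)^{-1/\gamma}$, we conclude that

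$$|\mathcal H(t)|\le C\big(e(t)+t^{-\beta}\big).\tag{3.26}$$

**Step 3. Summation in time.** The integrand on the right of (3.25) is at most $C(\mathcal I+\sqrt{\mathcal ED})$. Also $\mathcal E\le\mathcal I+\mathcal J$ a.e. By (3.4),

$$\int_j^{j+1}\big(\mathcal I+\sqrt{\mathcal ED}\big)\,\mathrm dt\le C\sqrt{\mathcal E(j)}\Big(\int_j^{j+1}D\,\mathrm dt\Big)^{1/2}.$$

For large integers $n<n'$, let $\Sigma:=\sum_{j=n}^{n'}\mathcal E(j)$. Then (3.24)–(3.26) and (3.20) give

$$\Sigma\le\mathcal E(n)+\int_n^{n'}\mathcal E\,\mathrm dt\le C\big(e(n)+n^{-\beta}\big)+C\sqrt{\Sigma\,\mathcal E(n)} .$$

Hence $\Sigma\le C(e(n)+n^{-\beta})$. Take $n=\lceil t/2\rceil$ and $n'=\lfloor t\rfloor$. Since $\mathcal E$ is nonincreasing, (3.23) follows. □

## 4. PROOF OF MAIN THEOREMS

### 4.1. Proof of Theorem 2.1

We first construct a solution.

**Step 1. The difference scheme.** Let $h=M/n$ and $x_j=jh$. The unknowns are $0=r_0<r_1(t)<\dots<r_n(t)$. Put

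$$\eta_j=\frac{r_j^3}3,\qquad u_j=\dot r_j,\qquad v_j=\frac{\eta_j-\eta_{j-1}}h,\qquad V^n=\eta_n .$$

For $1\le j\le n$ we solve

$$\dot u_j+r_j^2\,\frac{\sigma_{j+1}-\sigma_j}h+\frac{x_j}{r_j^2}=0,\qquad \sigma_j:=v_j^{-\gamma}-\nu\frac{\dot v_j}{v_j}+\kappa\frac{\dot V^n}{V^n},\qquad \sigma_{n+1}:=0.\tag{4.1}$$

Initially, $v_j$ and $u_j$ are the averages of $v_{\rm in}$ and $u_{\rm in}$ over $(x_{j-1},x_j]$.

Let $x^n,r^n,u^n,v^n$ be the step functions with values $x_j,r_j,u_j,v_j$ on $(x_{j-1},x_j]$, and define $E^n$ from them. Set

$$\eta^n:=\int_0^xv^n\,\mathrm dy,\qquad \hat r^n:=(3\eta^n)^{1/3}\le r^n .$$

Let $d^n(t,z):=\dot v_j/v_j$ for $r_{j-1}<z<r_j$, and $d^n:=0$ for $z>r_n$. Define $D^n$ from $d^n$. Summing (4.1) gives three exact identities.

- Multiplication by $hu_j$ gives (2.4) for $E^n$, with equality.
- Multiplication by $h\varphi(r_j)$ gives (2.5), with $\hat r^n$ in the pressure term and $r^n,x^n$ elsewhere.
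- Multiplication by $hr_j^{-2}$ and summation over the outer indices gives
$$\sigma_j=\dot\psi_j+P_j+Q_j,\qquad (\psi_j,P_j,Q_j):=\sum_{i\ge j}h\Big(\frac{u_i}{r_i^2},\frac{x_i}{r_i^4},\frac{2u_i^2}{r_i^3}\Big).\tag{4.2}$$

Jensen's inequality and dominated convergence show that $\limsup E^n(0)\le E(0)$. The proofs of Lemma 3.1, of the first bound in (3.3), and of (3.7) use only the three identities above. They therefore apply to the scheme, uniformly in $n$. In particular, for fixed $n$ each $v_j$ is bounded below and each $u_j$ is bounded, so (4.1) has a global solution.

**Step 2. Compactness away from $x=0$.** Fix $T,\delta>0$. By (3.2), $V^n\le C_T$. Let $\psi^n,P^n,Q^n$ be the step functions given by (4.2). They are bounded by $C_\delta$ for $x\ge\delta$. So (3.7) gives

$$C_{\delta,T}^{-1}\big(v^n(0,x)^\gamma+t\big)\le v^n(t,x)^\gamma\le C_{\delta,T}\big(v^n(0,x)^\gamma+t\big)\quad\text{on }[0,T]\times[\delta,M].\tag{4.3}$$

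Since $v^n(0)\to v_{\rm in}$ in $L^1$, (4.3) and (3.2) make $\eta^n$ equicontinuous on this set. After passing to a subsequence, $r^n$ and $\hat r^n$ converge to a function $r$, locally uniformly on $[0,\infty)\times(0,M]$. We may also assume that $u^n\rightharpoonup u=\partial_tr$ and $d^n\rightharpoonup d$ weakly in the corresponding $L^2$ spaces.

Set $\eta=r^3/3$ and $W(t)=\eta(t,0+)$. The identity $\partial_t\eta^n=\int_0^{\hat r^n}d^nz^2\,\mathrm dz$ passes to the limit and gives condition (2). By (4.3), $\eta(t,\cdot)$ is absolutely continuous. By condition (2) and (4.3), $v=\partial_x\eta$ has a positive representative that is absolutely continuous in $t$ for a.e. $x$.

By (4.2) and (4.3), $\partial_t\psi^n$ is bounded in $L^2((\delta,T)\times(\delta,M))$. Also

$$|\psi^n(t,x)-\psi^n(t,y)|\le C_\delta(|x-y|+h)^{1/2}\qquad\text{for }x,y\ge\delta .$$

As $\psi^n$ is bounded, it follows that $\psi^n\to\psi$ strongly in $L^2((0,T)\times(\delta,M))$.

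Next, we have

$$|r_i^2u_i-r_j^2u_j|\le\sqrt{D^n}\,|\eta_i-\eta_j|^{1/2},\qquad |r_j^2u_j|\le\sqrt{\eta_jD^n}.$$

So on subintervals of $[\delta,M]$ of length $\varepsilon$, the oscillation of $u^n/(r^n)^2$ is $o(1)\sqrt{D^n}$ as $\varepsilon,h\to0$. Its averages over these intervals are difference quotients of $-\psi^n$, up to an error that vanishes with $h$. These converge strongly. Hence

$$u^n\to u\quad\text{strongly in }L^2((0,T)\times(\delta,M)).$$

We can now pass to the limit in (3.7) for a.e. $x$. It follows that $v^n\to v$ in measure, and that $Av^\gamma$ agrees a.e. with the right side of (3.7). Thus, for a.e. $x$, the function $\psi(\cdot,x)$ has an absolutely continuous representative with the correct initial value, and (2.1) holds.

The corresponding functions $\mathbf 1_{(x,M)}$ span a dense subspace of $L^2(\delta,M)$, and $u\in L^\infty(0,\infty;L^2)$. Therefore $u$ has a weakly continuous representative with $u(0)=u_{\rm in}$. This proves conditions (1) and (4).

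**Step 3. Absence of concentration.** Split the integral according to whether $r^n<\delta$. By (3.3) and (3.2),

$$\int_0^T\!\!\int_0^\varepsilon(u^n)^2\,\mathrm dx\,\mathrm dt\le C_T\sqrt\delta+\frac{C\varepsilon}\delta .$$

Hence $u^n\to u$ in $L^2((0,T)\times(0,M))$.

For the pressure, let $0\le\chi\le1$ be a Lipschitz cutoff that vanishes on $[0,\delta/2]$ and equals one on $[\delta,\infty)$. For $0<\varepsilon<1$ put $\omega_j=\chi(r_j)\min\{v_j,\varepsilon\}$. When $r_j\ge\delta/2$, the quantities $\psi_j,P_j,Q_j$ are bounded by $C_\delta$. Moreover,

$$\omega_j\le\varepsilon,\qquad |\dot\omega_j|+\omega_j\frac{|\dot v_j|}{v_j}\le C_\delta\varepsilon|u_j|+2\sqrt\varepsilon\,\frac{|\dot v_j|}{\sqrt{v_j}} .$$

Multiply (4.2) by $h\omega_j$, sum over $j$, and integrate by parts in time. Together with (3.3), this gives

$$\int_0^T\!\!\int_{\{v^n\le\varepsilon\}}(v^n)^{1-\gamma}\,\mathrm dx\,\mathrm dt\le C_T\sqrt\delta+C_{\delta,T}\sqrt\varepsilon .$$

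So $(v^n)^{1-\gamma}$ is equi-integrable, and it converges to $v^{1-\gamma}$ in $L^1((0,T)\times(0,M))$. The gravitational terms converge by (3.1) and dominated convergence.

Therefore (2.5) passes to the limit. By weak continuity it holds for all $t_1$ and $t_2$. Along a subsequence, $E^n(t)\to E(t)$ for a.e. $t$, and the dissipation (2.2) is weakly lower semicontinuous. This gives (2.4) for $t_1=0$ and a.e. $t_1$, and for a.e. $t_2$. It extends to all $t_2$ because $E$ is lower semicontinuous in time. The construction is complete.

**Step 4. Large-time behaviour.** Let $(\eta,d)$ be any finite energy solution. Lemma 3.5 gives (2.6). Lemma 3.7 gives $r\to\bar r$ uniformly. Lemmas 3.6–3.8 give $K\le E-\bar E=o(t^{-1})$.

By dominated convergence $G\to\bar G$, and hence $U\to\bar U$. This says that $\|\rho(t)\|_{L^\gamma}\to\|\bar\rho\|_{L^\gamma}$. The uniform convergence of $r$ implies $\rho(t)\rightharpoonup\bar\rho$. Since $L^\gamma$ is uniformly convex, the convergence is strong. This proves (2.7). □

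### 4.2. Proof of Theorem 2.2

In Lagrangian variables, $h_0=(M-x)v_{\rm in}^\gamma$. By (A.1), the hypothesis means that $v_{\rm in}\le C\bar v$ on some interval $[M-\delta_0,M)$, where $\delta_0\le M/2$. By (3.15), the function $\Theta:=\bar pZ=As^\gamma$ is bounded on this interval, uniformly in time.

**Step 1. The outer layers.** Lemma 3.3 gives

$$\partial_t(\Theta-1)=-k(P+Q)(\Theta-1)+k(\bar pA-P-Q).$$

For $x\ge M/2$ and times after $t_0$, (3.6) and (3.20) give

$$|A-1|\le Ce(t_0),\qquad |P-\bar p|\le C\bar pN\le C\bar p\,e(t_0),\qquad \int_{t_0}^\infty Q\,\mathrm d\tau\le Ce(t_0).$$

Since $P\ge c\bar p$, Duhamel's formula yields

$$\Big|s(t,x)^\gamma-1-\big(\Theta(t_0,x)-1\big)e^{-k\int_{t_0}^t(P+Q)}\Big|\le Ce(t_0)\tag{4.4}$$

for $t\ge t_0$ and a.e. $x\ge M-\delta_0$. Taking $t_0=t/2$ and using $|s-1|\le|s^\gamma-1|$, we obtain

$$|s(t,x)-1|\le Ce^{-ct(M-x)}+Ce(t/2).\tag{4.5}$$

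**Step 2. Proof of (2.8).** Let $\delta\le\delta_0$. Integrate (4.5) against $\bar v\le C(M-x)^{-1/\gamma}$ over $(M-\delta,M)$, and add (3.21). The resulting bound is nonincreasing in $t$, so

$$e(t)\le Ct^{-\beta}+C\delta^\beta e(t/2)+C_\delta\sqrt{\mathcal E(t)} .$$

Fix $\delta$ so that $C\delta^\beta\le1/8$. By (3.23) and Young's inequality, for large $t$,

$$C_\delta\sqrt{\mathcal E(t)}\le\tfrac18e(t/2)+Ct^{-\beta}.$$

Hence $e(t)\le\frac14e(t/2)+Ct^{-\beta}$. Since $2^\beta/4<1$, iteration gives $e(t)\le C(1+t)^{-\beta}$. Then (3.23) gives $\mathcal E(t)\le C(1+t)^{-1-\beta}$. This proves (2.8).

**Step 3. Proof of (2.9).** Fix $L\ge1$ and $\delta\le\delta_0$. We split

$$V-\bar V=W+\int\bar v(s-1)\,\mathrm dx$$

into three parts.

The cavity and the region $x<M-\delta$ contribute at most $C_\delta t^{-(1+\beta)/2}=o(t^{-\beta})$, by (3.21) and (2.8).

The region $L/t<M-x<\delta$ contributes at most $C(e^{-cL}+\delta^\beta)t^{-\beta}$, by (4.5).

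It remains to consider the layer $M-x\le L/t$. For fixed $t_0$, (3.6) and (3.7) give $\Theta(t_0,x)=\Theta(0,x)+O(\bar p(x))$. As $x\to M$,

$$\Theta(0,x)=\bar p\,v_{\rm in}^\gamma\,e^{k\psi(0,x)}\Big(\frac{\bar V}{V(0)}\Big)^{\gamma\theta}\longrightarrow\frac{\ell M}{\bar R^4}\Big(\frac{\bar R}{R_0}\Big)^{3\gamma\theta}=\Lambda .$$

Uniformly in the layer,

$$\Big|\int_{t_0}^t(P+Q)\,\mathrm d\tau-\bar pt\Big|\le\frac{CL}t\Big(1+t_0+\int_0^tN\,\mathrm d\tau\Big)\to0\qquad\text{as }t\to\infty .$$

Let $t\to\infty$ and then $t_0\to\infty$ in (4.4). We find

$$s^\gamma=1+(\Lambda-1)e^{-k\bar pt}+o(1)$$

uniformly in the layer. Substitute $y=ktM(M-x)/\bar R^4$ and use (A.1). The contribution of the layer is

$$\frac{\bar R^4}M(kt)^{-\beta}\Big(\int_0^L\Big[\big(1+(\Lambda-1)e^{-y}\big)^{1/\gamma}-1\Big]y^{-1/\gamma}\,\mathrm dy+o(1)\Big).$$

Multiply the three contributions by $t^\beta$ and let $t\to\infty$. Then let $L\to\infty$ and $\delta\to0$. Since $V-\bar V=(\bar R^2+o(1))(R-\bar R)$, we obtain (2.9). □

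## APPENDIX A. STATIONARY STATES

We use the following classical result [4, Chapter IV]; see also [12].

**Theorem A.1.** *Let $\gamma>4/3$ and $M>0$. Equation (1.5) has a unique continuous, radially decreasing, compactly supported solution $\bar\rho$ of mass $4\pi M$. It is positive in an open ball $B_{\bar R}$ and vanishes outside it.*

Since $\bar p(0)<\infty$, the weight $w$ in (2.3) is integrable. It is also continuous and positive on $(0,M]$. Therefore

$$c(M-x)\le\bar p(x)=\bar v(x)^{-\gamma}\le C(M-x),\qquad \lim_{x\to M}\frac{\bar p(x)}{M-x}=\frac M{\bar R^4}.\tag{A.1}$$

By (2.3) and Fubini's theorem,

$$\int_0^M\bar pF\,\mathrm dx=\int_0^Mw(x)\int_0^xF(y)\,\mathrm dy\,\mathrm dx\tag{A.2}$$

whenever $\bar pF$ is integrable. The choice $F=\bar v$ gives

$$3(\gamma-1)\bar U=\bar G.\tag{A.3}$$

## APPENDIX B. SOME INEQUALITIES

**Lemma B.1.** *Let $F\in C^1(0,\infty)$ be convex with $F'\le1$. Then*

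$$\bar\eta(x)F(\zeta(t,x))\le W(t)+\int_0^x\bar vF(s)\,\mathrm dy .$$

*Proof.* We have $\zeta=W/\bar\eta+\langle s\rangle$, where $\langle\cdot\rangle$ is the average over $(0,x)$ with weight $\bar v$. Since $F'\le1$, we get $F(\zeta)\le W/\bar\eta+F(\langle s\rangle)$. Now apply Jensen's inequality. □

**Lemma B.2.** *Let $\gamma>4/3$ and $y>0$.*

*(a) We have $0\le\phi_{4/3}\le\phi_\gamma$. For each $L$ there is $c_L>0$ such that $\phi_{4/3}\le(1-c_L)\phi_\gamma$ on $(0,L]$.*

*(b) We have $|y-1|\le C\big(\phi_\gamma(y)+\sqrt{\phi_\gamma(y)}\big)$. If $|y-1|\ge\varepsilon$, then $y+y^{-1/3}\le C_\varepsilon\phi_\gamma(y)$.*

*(c) The function $\phi_*(y):=(1-y^{-\gamma})\max\{y-1,-y\}$ satisfies $\phi_*\ge c\phi_\gamma$. Let $0<\gamma_2<\gamma$, and let $H$ be the convex $C^1$ function that equals $\gamma_2(y-1)^2$ for $|y-1|\le\varepsilon$ and is affine on each side of this interval. If $\varepsilon$ is small, then $H\le\phi_*$ and $H'\le1$.*

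*Proof.* For $q>1$, the function $\phi_q$ behaves like $y^{1-q}/(q-1)$ at zero, like $\frac q2(y-1)^2$ at one, and like $y$ at infinity. For $y\ne1$ it is positive and strictly increasing in $q$. This proves (a) and (b).

The function $\phi_*$ is positive for $y\neq1$. At the same three points it behaves like $y^{1-\gamma}$, $\gamma(y-1)^2$ and $y$. Hence $\phi_*\ge c\phi_\gamma$. Moreover, $\phi_*\ge\gamma_2(y-1)^2$ in a fixed neighbourhood of one, and $\phi_*\ge c|y-1|$ outside it. The claim on $H$ follows from

$$H\le\gamma_2\min\{(y-1)^2,\,2\varepsilon|y-1|\},\qquad H'\le2\gamma_2\varepsilon .\qquad\square$$
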